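\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dreg}{\delta_{\mathrm{reg}}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathfrak{S}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Severi varieties in dimension at least three:\\
regular components for almost every number of nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The divisors with exactly $\delta$ nodes in a linear system form a Severi variety.
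A component of it is regular if the nodes impose independent conditions, which bounds $\delta$ by the dimension of the system.
We prove that this bound is sharp up to an additive constant for the powers of any ample line bundle on any smooth complex projective variety of dimension at least three.
This answers a question of Ciliberto and Galati up to an error that does not depend on the degree.
Even for surfaces in $\PP^3$, only the leading term of the answer was known.

The proof starts from a Chebyshev hypersurface, which has too many nodes, and pulls it back along a general projection.
The monodromy of the projection allows us to keep an almost maximal independent set of nodes and to smooth all other singularities.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{section_introduction}

A node is the simplest singularity of a hypersurface, and acquiring one is a single condition on the equation.
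The members of a linear system with $\delta$ nodes are therefore expected to form a family of codimension $\delta$.
For plane curves, Severi \cite{Sev21} showed that this is always correct and that every number of nodes up to the maximum occurs.
Chiantini and Ciliberto \cite{CC99} constructed families of the expected dimension on general surfaces in $\PP^3$.

In higher dimension, the count of conditions can fail badly.
Chmutov's surfaces of degree $d$ have about $5d^3/12$ nodes \cite{Chm92}, although there are only about $d^3/6$ parameters, and nodal surfaces can have obstructed deformations \cite{Klo17}.
One would like to know for which $\delta$ there exists at least one family that behaves as in Severi's theory.

To make this precise, let $X$ be a smooth connected complex projective variety of dimension $n$ and $N$ be a line bundle on $X$.
The Severi variety $V_\delta(N)\subseteq |N|$ consists of the divisors with $\delta$ nodes and no other singularities.
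A component is called regular if the nodes of its general member impose independent conditions on $|N|$.
It then has codimension $\delta$, and the nodes can be smoothed independently.
We write $\dreg(N)$ for the largest $\delta$ for which a regular component exists, so that
\begin{equation}\label{eq_TrivialBound}
	\dreg(N)\leq \dim |N|.
\end{equation}
Ciliberto and Galati \cite[Problem 4.3]{CG24} ask for the value of $\dreg(N)$ when $X$ is a threefold.

Several lower bounds are available.
On $\PP^3$, a degeneration argument gives $\dreg(\OO(d))\geq\binom{d-1}{2}$ \cite[Thm. 4.6]{CG24}, see also \cite{CG26}.
Kloosterman \cite{Klo26} obtains about $(d/n)^n$ independent nodes on $\PP^n$ from complete intersections.
The strongest result for $\PP^n$ is due to Shustin and Westenberger \cite{SW04}.
Their patchworking construction covers all simple singularities and attains the optimal leading term $d^n/n!$, but not the lower terms of \eqref{eq_TrivialBound}.
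On an arbitrary variety, the known results reach only a fraction of \eqref{eq_TrivialBound}, see \cite[\S 7.2]{GLS06}.
For instance, double points in general position are independent in large degree by the theorem of Alexander and Hirschowitz \cite{AH00}, but each of them uses $n+1$ parameters.

We show that all but a bounded number of the parameters can be turned into nodes, on every variety of dimension at least three.

\begin{theorem}\label{MainThmIntro}
Let $X$ be a smooth connected complex projective variety of dimension $n\geq 3$, let $L$ be an ample line bundle and $M$ be any line bundle on $X$.
There exists a constant $c=c(X,L,M)$ such that $V_\delta(M\otimes L^d)$ has a regular component whenever $d\geq 0$ and
\[
	0\leq\delta\leq \dim|M\otimes L^d|-c .
\]
In particular, $\dreg(M\otimes L^d)=\dim|M\otimes L^d|-O(1)$ as $d\to\infty$.
\end{theorem}

The first case is that of surfaces in $\PP^3$, where we obtain
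\[
	\dreg(\OO(d))=\frac{d^3}{6}+d^2+\frac{11\,d}{6}+O(1).
\]
In general, if $X$ is embedded in $\PP^R$ by a high power of $L$, then some hyperplane is tangent to $X$ at exactly $R-c$ points, and these points are linearly independent.
The assumption $n\geq 3$ is necessary, because a plane curve of degree $d$ has at most $\binom{d}{2}=\dim|\OO(d)|-2d$ nodes.
The constant cannot be omitted either (Corollary~\ref{corollary_Pn}).
We do not determine its optimal value.

The proof removes nodes from a divisor that has too many.
For odd $m$, the Chebyshev polynomial $T_m$ defines the nodal hypersurface
\begin{equation}\label{eq_ChebyshevHypersurface}
	T_m(x_1)+\ldots+T_m(x_n)+n-2=0 .
\end{equation}
An expansion in the Chebyshev basis shows that the polynomials of degree $m+O(1)$ through its nodes form a space of bounded dimension.
The nodes thus contain an independent subset $S$ of the desired size.
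The difficulty is that a deformation which preserves the nodes in $S$ may be forced to preserve others as well.
To exclude this, we need $S$ to be a flat: every other node must be avoided by some section that vanishes on $S$.
We find such a set after pulling \eqref{eq_ChebyshevHypersurface} back along a general projection $X\to\PP^n$ of large but fixed degree, even if $X$ is $\PP^n$ itself.
By monodromy, the nodes in each fibre are interchangeable.
This symmetry expresses the size of a suitable independent flat through a partition of the nodes of \eqref{eq_ChebyshevHypersurface}, and an inequality for Hilbert functions on grids shows that no partition causes more than a bounded loss.

Section~\ref{section_severi} reduces the theorem to the existence of large independent flats.
The two interpolation estimates for Chebyshev nodes are proven in Section~\ref{section_chebyshev}, which is the only place where $n\geq 3$ is needed.
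Section~\ref{section_projection} treats the monodromy of a projection and its combinatorial consequence.
These parts are assembled in Section~\ref{section_proofMain}.

\section{Severi varieties and independent flats}
\label{section_severi}

We fix the terminology for linear conditions imposed by points, using the language of matroids \cite{Oxl11}.
We then give a criterion for smoothing all singularities of a divisor except for a chosen set of nodes.

\subsection{Conditions imposed by points}

Let $N$ be a line bundle on $X$ and $P\subseteq X$ be a finite set.
The \textbf{rank} $r(S)$ of a subset $S\subseteq P$ is the rank of the evaluation map
\[
	H^0(X,N)\to\bigoplus_{p\in S}N|_p .
\]
This is the rank function of a matroid on $P$.
In particular, it is submodular, that is, $r(S\cup S')+r(S\cap S')\leq r(S)+r(S')$.
The set $S$ is \textbf{independent} if $r(S)=|S|$, and a minimal dependent set is a \textbf{circuit}.
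The \textbf{closure} $\cl(S)$ is the set of common zeros in $P$ of the sections that vanish on $S$.
If $\cl(S)=S$, then $S$ is a \textbf{flat}.
We abbreviate $S\cup\{x\}$ by $S+x$.

Every subset $S'$ of an independent flat $S$ is again an independent flat.
Indeed, we have $\cl(S')\subseteq S$, and no point of $S\setminus S'$ lies in $\cl(S')$ because $S$ is independent.

\begin{example}\label{example_CompleteGraph}
Independent flats can be much smaller than bases.
Consider the points $[e_i-e_j]$, $1\leq i<j\leq k$, in $\PP^{k-1}$ with $N=\OO(1)$, viewed as the edges of a complete graph.
The independent sets are the forests, and the total rank is $k-1$.
Two adjacent edges have a third one in their closure.
Hence, the independent flats are the matchings and have at most $k/2$ elements.
\end{example}

\subsection{Smoothing the other singularities}

A \textbf{node} of a divisor is a point at which a local equation and its differential vanish, while its Hessian is nondegenerate.

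\begin{definition}
The \textbf{Severi variety} $V_\delta(N)$ is the locally closed subset of $|N|$ of divisors whose singular locus consists of exactly $\delta$ nodes.
A member is \textbf{regular} if its set of nodes is independent.
An irreducible component is \textbf{regular} if its general member is.
\end{definition}

Regularity is an open condition on $V_\delta(N)$, so a regular component exists as soon as a regular member does.
In the following version of the classical deformation argument, the initial divisor may be reducible or non--reduced away from $P$.

\begin{proposition}\label{proposition_Smoothing}
Let $s_0\in H^0(X,N)$ be nonzero and $P$ be a finite set of nodes of the divisor of $s_0$.
Assume that the sections of $N$ which vanish on $P$ have no other common zero.
If $S\subseteq P$ is an independent flat, then $V_\delta(N)$ has a regular component for all $0\leq\delta\leq |S|$.
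\end{proposition}
\begin{proof}
After passing to a subset of $S$, we may assume $\delta=|S|$.
For $p\in S$, choose coordinates and a trivialization of $N$ near $p$.
Since the Hessian of $s_0$ at $p$ is nondegenerate, there is a closed ball $K_p$ around $p$ in which every section $s$ close to $s_0$ has exactly one critical point $p(s)$.
This point is nondegenerate and depends holomorphically on $s$.
We take the balls to be disjoint.
The differential of the critical value $\varphi_p(s):=s(p(s))$ at $s$ is the evaluation $t\mapsto t(p(s))$.
As $S$ is independent, the set
\[
	\Sigma:=\{s\,\vert\,\varphi_p(s)=0\mbox{ for all }p\in S\}
\]
is a manifold near $s_0$.
For $s\in\Sigma$ close to $s_0$, the points $p(s)$ are independent, and the tangent space $T_s\Sigma$ consists of the sections that vanish at all of them.

The common zeros of $T_{s_0}\Sigma$ lie in $P$ by assumption, and hence in $\cl(S)=S$.
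Let $U\subseteq X$ be the complement of smaller closed balls around the points of $S$.
Since $\overline{U}$ is compact and disjoint from $S$, we can shrink $\Sigma$ so that $T_s\Sigma$ has no common zero on $U$ for any $s\in\Sigma$.
Then $\{(s,x)\in\Sigma\times U\,\vert\,s(x)=0\}$ is a manifold.
The critical points of its projection to $\Sigma$ are the pairs $(s,x)$ for which $x$ is a singular point of the divisor of $s$.
By Sard's theorem, there exists $s\in\Sigma$ whose divisor is smooth on $U$.
Its only singularity in $K_p$ is the node $p(s)$, and so it is a regular member of $V_\delta(N)$.
\end{proof}

\section{Interpolation on Chebyshev nodes}
\label{section_chebyshev}

This section provides two estimates that are uniform in the degree of the Chebyshev hypersurface.
The first says that few polynomials vanish on all of its nodes.
The second says that every way of splitting a grid of nodes increases the total number of conditions.

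Let $n\geq 3$ and $m=2g+1\geq 3$.
The Chebyshev polynomials are given by $T_m(\cos\theta)=\cos(m\theta)$ and $U_k(\cos\theta)=\sin((k+1)\theta)/\sin\theta$.
The critical points of $T_m$ are the $2g$ simple roots $\cos(j\pi/m)$, $1\leq j\leq m-1$, of $U_{m-1}$, and the critical values are $(-1)^j$.
We denote by $G^+$ and $G^-$ the sets of critical points with value $+1$ and $-1$.
Both have $g$ elements.

Let $F\in\C[x_0,\ldots,x_n]$ be the homogenization of the left hand side of \eqref{eq_ChebyshevHypersurface}.
It defines one of Chmutov's \textbf{Chebyshev hypersurfaces} \cite{AGV88}.
Its section by $x_0=0$ is a Fermat hypersurface, so there are no singular points at infinity.
An affine point of the hypersurface is singular if and only if all of its coordinates are critical for $T_m$, and then exactly one of them lies in $G^+$.
Hence, the common zero set of the $n+1$ partial derivatives of $F$ is the disjoint union of grids
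\begin{equation}\label{eq_Nodes}
	Z=Z_1\cup\ldots\cup Z_n,\qquad
	Z_i:=\{x\in\C^n\,\vert\,x_i\in G^+,\ x_j\in G^-\mbox{ for }j\neq i\}.
\end{equation}
At these points the Hessian is diagonal and invertible, so they are nodes.

\subsection{Polynomials through all nodes}

Polynomials of low degree through the nodes of Chebyshev hypersurfaces were studied by Dimca and Sticlaru \cite{DS12}.
We need a bound in degrees slightly above $m$.

\begin{lemma}\label{lemma_Kernel}
For every integer $a\geq 0$, there is a constant $\kappa(n,a)$, independent of $m$, such that the polynomials of degree at most $m+a$ that vanish on $Z$ form a space of dimension at most $\kappa(n,a)$.
\end{lemma}
\begin{proof}
By division, we can write such a polynomial as $q+\sum_i q_i\,U_{m-1}(x_i)$, where $\deg(q_i)\leq a+1$, $\deg(q)\leq m+a$, and $q$ has degree at most $m-2$ in each variable.
The $q_i$ range over a space of bounded dimension and $q$ vanishes on $Z$.
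It remains to bound the dimension of the space of possible $q$.

Set $Q:=\{0,\ldots,g-1\}^n$.
For $\alpha\in Q$ and $I\subseteq\{1,\ldots,n\}$, let $\alpha^I$ be obtained by replacing $\alpha_i$ with the larger number $m-2-\alpha_i$ for all $i\in I$.
Every element of $\{0,\ldots,m-2\}^n$ arises in this way exactly once.
With $U_\beta:=\prod_i U_{\beta_i}(x_i)$ and $|\beta|:=\sum_i\beta_i$, we have
\[
	q=\sum_{\alpha\in Q}\sum_{I}c_{\alpha,I}\,U_{\alpha^I},
	\qquad\mbox{where } c_{\alpha,I}=0\mbox{ unless }|\alpha^I|\leq m+a .
\]
For $\theta=j\pi/m$, we have $\sin((m-1-k)\theta)=-(-1)^j\sin((k+1)\theta)$.
Thus, $U_{m-2-k}=-U_k$ on $G^+$ and $U_{m-2-k}=U_k$ on $G^-$.
On $Z_i$, the function $U_{\alpha^I}$ therefore equals $-U_\alpha$ if $i\in I$ and $U_\alpha$ otherwise.
The $U_\alpha$ with $\alpha\in Q$ are linearly independent on the grid $Z_i$, and so
\begin{equation}\label{eq_CoefficientRelations}
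	\sum_{I\not\ni i}c_{\alpha,I}=\sum_{I\ni i}c_{\alpha,I}
	\qquad(\alpha\in Q,\ 1\leq i\leq n).
\end{equation}

Call $\alpha$ exceptional if one of the following holds.
\begin{enumerate}
\item We have $|\alpha^{\{i\}}|\leq m+a$ for all $i$.
This means $|\alpha|-2\alpha_i\leq a+2$, and summing over $i$ gives $(n-2)\,|\alpha|\leq n\,(a+2)$.
\item We have $|\alpha^{\{i,j\}}|\leq m+a$ for some $i\neq j$.
This means $(g-1-\alpha_i)+(g-1-\alpha_j)+\sum_{l\neq i,j}\alpha_l\leq a+1$.
\end{enumerate}
Since $n\geq 3$, the number of exceptional $\alpha$ is bounded in terms of $n$ and $a$.

If $\alpha$ is not exceptional, then $c_{\alpha,I}=0$ for $|I|\geq 2$, and $c_{\alpha,\{i\}}=0$ for at least one $i$.
Equation \eqref{eq_CoefficientRelations} now reads $\sum_I c_{\alpha,I}=2\,c_{\alpha,\{i\}}$ for all $i$.
Hence, the sum and all $c_{\alpha,\{i\}}$ vanish, and so does $c_{\alpha,\emptyset}$.
It follows that $q$ lies in the span of the boundedly many $U_{\alpha^I}$ with $\alpha$ exceptional.
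\end{proof}

\subsection{Hilbert functions of subsets of a grid}

For a finite set $\Lambda\subseteq\C^n$, we denote by $h_D(\Lambda)$ the dimension of the space of restrictions to $\Lambda$ of polynomials of degree at most $D$.
The idea of bounding $h_D$ from below through standard monomials and a combinatorial inequality appears in the work of Nie and Wang \cite{NW15}.
We require a strict form of such a bound.

Order $Q=\{0,\ldots,g-1\}^n$ coordinatewise and let $Q_k:=\{\alpha\in Q\,\vert\,|\alpha|=k\}$.
Products of chains have the \textbf{normalized matching property}, see \cite{Har74} and \cite[Ch. 4]{And87}:
if $0\leq k<n(g-1)$, $\mathcal{A}\subseteq Q_{k+1}$, and $\partial\mathcal{A}\subseteq Q_k$ is the set of elements below some element of $\mathcal{A}$, then
\begin{equation}\label{eq_NormalizedMatching}
	\frac{|\partial\mathcal{A}|}{|Q_k|}\geq\frac{|\mathcal{A}|}{|Q_{k+1}|}.
\end{equation}

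\begin{lemma}\label{lemma_Margin}
Let $\Gamma\subseteq\C^n$ be a product of $n$ sets with $g$ elements each, let $D\geq 0$ and $\rho:=h_D(\Gamma)/g^n$.
Then $\rho$ is the proportion of $\alpha\in Q$ with $|\alpha|\leq D$, and every nonempty proper subset $\Lambda\subseteq\Gamma$ satisfies
\[
	h_D(\Lambda)\geq\rho\,|\Lambda|+\min\{\rho,1-\rho\}.
\]
\end{lemma}
\begin{proof}
Fix a graded monomial order.
For $\Lambda\subseteq\Gamma$, let $\Delta$ be the set of exponents of the standard monomials of the vanishing ideal of $\Lambda$.
This ideal contains a univariate polynomial of degree $g$ in each variable, so $\Delta$ is a downward closed subset of $Q$.
By \cite[Ch. 5, \S 3 and Ch. 9, \S 3]{CLO15}, we have $|\Delta|=|\Lambda|$, and $h_D(\Lambda)$ is the number of $\alpha\in\Delta$ with $|\alpha|\leq D$.
For $\Lambda=\Gamma$, this is the first statement.

Now let $\Lambda$ be nonempty and proper.
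Set $t:=n(g-1)$ and $\theta_k:=|\Delta\cap Q_k|/|Q_k|$.
The set $\Delta$ contains the smallest element of $Q$ but not the largest.
Together with \eqref{eq_NormalizedMatching}, this gives
\[
	1=\theta_0\geq\theta_1\geq\ldots\geq\theta_t=0 .
\]
For $0\leq j<t$, let $\lambda_j:=\theta_j-\theta_{j+1}$ and $w_j:=|Q_0|+\ldots+|Q_j|$.
The $\lambda_j$ are nonnegative with sum $1$, and $1\leq w_j\leq g^n-1$.
Summation by parts yields $|\Lambda|=\sum_j\lambda_j\,w_j$ and $h_D(\Lambda)=\sum_j\lambda_j\min\{w_j,\rho\,g^n\}$.
Hence,
\[
	h_D(\Lambda)-\rho\,|\Lambda|
	=\sum_{j=0}^{t-1}\lambda_j\,\min\{(1-\rho)\,w_j,\ \rho\,(g^n-w_j)\}
	\geq\min\{\rho,1-\rho\}.\qedhere
\]
\end{proof}

It is essential in the next statement that the factor in front of $\nu$ does not depend on $a$.

\begin{corollary}\label{corollary_Partition}
Fix $a\geq 0$ and let $m$ be sufficiently large.
If one of the grids $Z_i$ from \eqref{eq_Nodes} is partitioned into $\nu\geq 2$ nonempty sets $\Lambda_1,\ldots,\Lambda_\nu$, then
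\[
	\sum_{j=1}^\nu h_{m+a}(\Lambda_j)-h_{m+a}(Z_i)\geq\frac{\nu}{2\,n!}.
\]
\end{corollary}
\begin{proof}
By Lemma~\ref{lemma_Margin} with $D=2g+1+a$, the left hand side is at least $\nu\min\{\rho,1-\rho\}$.
As $g\to\infty$, the proportion $\rho$ tends to the volume of $\{y\in[0,1]^n\,\vert\,y_1+\ldots+y_n\leq 2\}$.
This region contains the simplex $\sum_i y_i\leq 1$.
Since $n\geq 3$, its complement in the cube contains the simplex $\sum_i y_i>n-1$.
Both simplices have volume $1/n!$, and so $\min\{\rho,1-\rho\}\geq 1/(2\,n!)$ for large $m$.
\end{proof}

\section{General projections}
\label{section_projection}

Example~\ref{example_CompleteGraph} shows that a large rank alone does not yield a large independent flat.
We obtain the missing structure by lifting a point set along a finite map.

Let $A$ be a very ample line bundle on $X$ whose self--intersection number $e$ exceeds $n$.
We choose general sections $u_0,\ldots,u_n$ of $A$.
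They define a finite flat morphism
\[
	\pi:X\to\PP^n
\]
of degree $e$ with $\pi^*\OO(1)=A$.

\subsection{Monodromy over several points}

We begin with a classical fact, which underlies the uniform position principle \cite[Ch. III, \S 1]{ACGH85}.

\begin{lemma}\label{lemma_Monodromy}
The monodromy group of $\pi$ is the symmetric group $\Sym_e$.
\end{lemma}
\begin{proof}
By Bertini's theorem, $u_2=\ldots=u_n=0$ is a smooth connected curve.
It is the preimage of a line, and $(u_0:u_1)$ is a general pencil of its hyperplane sections, hence a Lefschetz pencil.
The monodromy over this line is thus transitive and generated by transpositions, which makes it all of $\Sym_e$.
\end{proof}

We now extend uniform position to several fibres at once.
The points below them need not be general; it suffices to move them by a general projective transformation.

\begin{proposition}\label{proposition_Symmetry}
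Let $N$ be a line bundle on $X$ and $Z\subseteq\PP^n$ be any finite set.
For general $\gamma\in\PGL_{n+1}(\C)$, the map $\pi$ is \'etale over $\gamma Z$, and the rank function of $N$ on $\pi^{-1}(\gamma Z)$ is invariant under every permutation that maps each fibre of $\pi$ to itself.
\end{proposition}
\begin{proof}
Let $\mathcal{B}\subseteq\PP^n$ be a hypersurface outside of which $\pi$ is \'etale.
For $z\in Z$, the orbit map $\gamma\mapsto\gamma z$ is a locally trivial fibration $\PGL_{n+1}(\C)\to\PP^n$ with smooth connected fibres.
Denote by $\mathcal{B}_z$ the preimage of $\mathcal{B}$.
Its irreducible components are the preimages of those of $\mathcal{B}$.
If $z'\neq z$, then none of them is contained in $\mathcal{B}_{z'}$, because the stabilizer of $z$ is transitive on $\PP^n\setminus\{z\}$.

Let $\Omega$ be the complement of all $\mathcal{B}_z$.
For each $z$, the sets $\pi^{-1}(\gamma z)$ form a covering space of $\Omega$.
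Denote by $H\subseteq\prod_{z\in Z}\Sym_e$ the joint monodromy group of these coverings.
We claim that $H$ is the whole product.

Fix $z$.
The maps of fundamental groups
\[
	\pi_1(\Omega)\to\pi_1(\PGL_{n+1}(\C)\setminus\mathcal{B}_z)\to\pi_1(\PP^n\setminus\mathcal{B})
\]
are surjective.
By Lemma~\ref{lemma_Monodromy}, $H$ projects onto the factor $\Sym_e$ with index $z$.
The elements of $H$ that are trivial in all other factors therefore form a normal subgroup $H_z$ of this factor.
Take a small disc transversal to a component of $\mathcal{B}_z$ at a general point.
It misses $\mathcal{B}_{z'}$ for all $z'\neq z$, so the monodromy along its boundary lies in $H_z$.
The orbit map sends this boundary to a meridian of the corresponding component of $\mathcal{B}$.
Since $\PP^n$ is simply connected, these meridians normally generate $\pi_1(\PP^n\setminus\mathcal{B})$.
Hence, $H_z=\Sym_e$, which proves the claim.

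Let $\tilde{\Omega}\to\Omega$ be the finite \'etale cover that parametrizes $\gamma$ together with an enumeration of each fibre $\pi^{-1}(\gamma z)$.
By the claim, $\tilde{\Omega}$ is connected and thus irreducible.
For every subset of $Z\times\{1,\ldots,e\}$, the rank of the corresponding points of $X$ is constant outside a proper closed subset of $\tilde{\Omega}$.
If $\gamma$ avoids the images of these finitely many closed subsets, then no rank depends on the enumeration.
\end{proof}

\subsection{Independent flats in the presence of symmetry}

The next statement is purely combinatorial.
Its formula and the use of tight sets come from the Dilworth truncation of a submodular function \cite{Dil44,Lov77}.
Here, symmetry takes the place of the genericity assumed in that theory.

\begin{proposition}\label{proposition_Flat}
Let $r$ be the rank function of a matroid on a finite set $P$ in which every point has rank $1$, and let $\pi:P\to Z$ be a surjection.
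Assume that $r$ is invariant under every permutation that maps each fibre to itself.
Then there exist an independent flat $S\subseteq P$ and a partition of $Z$ into nonempty sets $\Lambda_1,\ldots,\Lambda_\nu$ such that
\[
	|S|=\sum_{j=1}^\nu\big(f(\Lambda_j)-1\big),
	\qquad\mbox{where } f(\Lambda):=r(\pi^{-1}(\Lambda)).
\]
\end{proposition}
\begin{proof}
Let $S$ be maximal among the independent flats that contain no entire fibre.
The empty set is such a flat, so $S$ exists.
For $\Lambda\subseteq Z$, set $\mu(\Lambda):=|S\cap\pi^{-1}(\Lambda)|$.
If $\Lambda$ is nonempty, then there is a point $x\in\pi^{-1}(\Lambda)\setminus S$, and $S+x$ is independent because $S$ is a flat.
Thus,
\begin{equation}\label{eq_Tight}
	\mu(\Lambda)\leq f(\Lambda)-1 .
\end{equation}
We call a nonempty set $\Lambda$ tight if equality holds.

We first show that every $z\in Z$ lies in a tight set.
If only one point of $\pi^{-1}(z)$ is outside $S$, then $\mu(\{z\})=|\pi^{-1}(z)|-1\geq f(\{z\})-1$ and $\{z\}$ is tight.
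Otherwise, choose $x\in\pi^{-1}(z)\setminus S$.
The set $S+x$ is independent and contains no entire fibre.
By maximality, it is not a flat, so there exists $y\in\cl(S+x)\setminus(S+x)$.

We claim that $\cl(S+x)$ contains a point $x'\in\pi^{-1}(z)\setminus(S+x)$.
If $\pi(y)=z$, take $x'=y$.
If not, let $x'$ be any point of $\pi^{-1}(z)\setminus(S+x)$.
The transposition of $x$ and $x'$ fixes $S$ and $y$, and so $y\in\cl(S+x')$.
Since $y\notin\cl(S)$, the exchange property gives $x'\in\cl(S+y)\subseteq\cl(S+x)$, as claimed.

Hence, $S+x+x'$ contains a circuit $C$.
It contains both $x$ and $x'$, because $S+x$ and $S+x'$ are independent.
Let $\Lambda:=\pi(C)$.
If $w\in C$ and $w'\notin C$ lie in the same fibre, then $(C\setminus\{w\})+w'$ is a circuit by symmetry, and so $w'\in\cl(C)$.
Therefore, $\pi^{-1}(\Lambda)\subseteq\cl(C)$ and $f(\Lambda)=|C|-1$.
On the other hand, $\mu(\Lambda)\geq|C|-2$.
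Thus, $\Lambda$ is a tight set containing $z$.

If two tight sets $\Lambda$ and $\Lambda'$ intersect, then \eqref{eq_Tight} and the submodularity of $f$ give
\[
	\mu(\Lambda\cup\Lambda')
	=\mu(\Lambda)+\mu(\Lambda')-\mu(\Lambda\cap\Lambda')
	\geq f(\Lambda)+f(\Lambda')-f(\Lambda\cap\Lambda')-1
	\geq f(\Lambda\cup\Lambda')-1 .
\]
So their union is tight, and the maximal tight sets form a partition of $Z$.
Summing $\mu$ over its parts yields the formula.
\end{proof}

\begin{example}
Let $P\subseteq\PP^3$ consist of three general points on each of several lines, with $N=\OO(1)$ and one fibre for each line.
For two skew lines, an independent flat contains at most one point of each line.
Its maximal size $2=(2-1)+(2-1)$ comes from the partition into singletons.
For three pairwise skew lines, the total rank is still $4$, but one point on each line gives an independent flat of size $3=4-1$.
\end{example}

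\subsection{Comparison with polynomials}

To apply Section~\ref{section_chebyshev} on $X$, we compare direct images with split bundles.

\begin{lemma}\label{lemma_Split}
Let $B$ be a line bundle on $X$ and $E:=\pi_*B$.
There exist integers $a\geq 0$ and $\ell\geq 1$ and morphisms of sheaves
\[
	\iota:E\to\OO(a)^{\oplus\ell}
	\qquad\mbox{and}\qquad
	\psi:E\to\OO(a)^{\oplus(e-n)},
\]
such that $\iota$ is injective and $\psi$ is surjective.
\end{lemma}
\begin{proof}
Since $\pi$ is finite and flat, $E$ is a vector bundle of rank $e$.
Choose $a\geq 0$ such that $E^\vee(a)$ is globally generated.
A basis of its sections defines $\iota$.
The locus where $e-n$ general sections of a globally generated bundle of rank $e$ are linearly dependent is empty or of codimension $n+1$.
On $\PP^n$ it is empty, and these sections define $\psi$.
\end{proof}

\section{Regular components with many nodes}
\label{section_proofMain}

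We are now ready to prove Theorem~\ref{MainThmIntro}.
The order of the choices matters: the projection comes first, then the twist $a$, and only then does the degree grow.

Fix $k$ such that $A:=L^k$ is very ample and its self--intersection number $e$ satisfies
\begin{equation}\label{eq_DegreeChoice}
	e-n\geq 2\,n\cdot n! .
\end{equation}
Let $\pi:X\to\PP^n$ be a general projection as in Section~\ref{section_projection}.

\begin{theorem}\label{MainThm}
Let $B$ be a globally generated line bundle on $X$, and let $a$ and $\ell$ be as in Lemma~\ref{lemma_Split}.
For all sufficiently large odd $m$, the Severi variety $V_\delta(A^m\otimes B)$ has a regular component whenever
\[
	0\leq\delta\leq h^0(X,A^m\otimes B)-\ell\,\kappa(n,a)-n .
\]
\end{theorem}

We set $N:=A^m\otimes B$ and $E:=\pi_*B$, so that $H^0(X,N)=H^0(\PP^n,E(m))$.
Let $m$ be odd and so large that Corollary~\ref{corollary_Partition} applies and that $\psi$ induces a surjection
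\begin{equation}\label{eq_Surjection}
	H^0(\PP^n,E(m))\to H^0(\PP^n,\OO(m+a))^{\oplus(e-n)} .
\end{equation}
The latter is possible by Serre vanishing for the kernel of $\psi$.

Fix a nonzero section $\beta$ of $B$, and let $F$ and $Z$ be as in Section~\ref{section_chebyshev}.
For general $\gamma\in\PGL_{n+1}(\C)$, the conclusion of Proposition~\ref{proposition_Symmetry} holds and $\beta$ has no zero on $\pi^{-1}(\gamma Z)$.
None of the choices above depends on the coordinates of $\PP^n$, so we may assume that $\gamma$ is the identity.
Let $r$ be the rank function of $N$ on
\[
	P:=\pi^{-1}(Z),
\]
and set $f(\Lambda):=r(\pi^{-1}(\Lambda))$ for $\Lambda\subseteq Z$.
As $\pi$ is \'etale over $Z$, the fibre $E(m)|_z$ at $z\in Z$ is the direct sum of the lines $N|_p$ with $\pi(p)=z$.
Hence, $f(\Lambda)$ is the dimension of the image $W_\Lambda$ of $H^0(\PP^n,E(m))$ in $\bigoplus_{z\in\Lambda}E(m)|_z$.
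The two estimates of Section~\ref{section_chebyshev} carry over to $f$ as follows.

\begin{lemma}\label{lemma_TotalRank}
We have $f(Z)\geq h^0(X,N)-\ell\,\kappa(n,a)$.
\end{lemma}
\begin{proof}
The map $\iota$ embeds the space of sections of $E(m)$ that vanish on $Z$ into the space of $\ell$--tuples of forms of degree $m+a$ that vanish on $Z$.
Now apply Lemma~\ref{lemma_Kernel}.
\end{proof}

\begin{lemma}\label{lemma_PartitionRank}
Every partition of $Z$ into nonempty sets $\Lambda_1,\ldots,\Lambda_\nu$ satisfies
\[
	\sum_{j=1}^\nu\big(f(\Lambda_j)-1\big)\geq f(Z)-n .
\]
\end{lemma}
\begin{proof}
The space $W_Z$ is a subspace of $\bigoplus_j W_{\Lambda_j}$, which settles the case $\nu\leq n$.
Assume $\nu>n$.
By \eqref{eq_Nodes}, some grid $Z_i$ meets $\nu'\geq\nu/n>1$ of the sets $\Lambda_j$.

For $\Lambda\subseteq Z_i$, denote by $R_\Lambda$ the space of restrictions to $\Lambda$ of polynomials of degree at most $m+a$.
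By \eqref{eq_Surjection}, applying $\psi$ in each fibre and forgetting the points outside $Z_i$ defines a surjection
\[
	\bigoplus_{j=1}^\nu W_{\Lambda_j}\to\bigoplus_{j=1}^\nu R_{\Lambda_j\cap Z_i}^{\oplus(e-n)} ,
\]
which maps $W_Z$ into $R_{Z_i}^{\oplus(e-n)}$.
We pass to the quotients and compare dimensions.
With Corollary~\ref{corollary_Partition} and \eqref{eq_DegreeChoice}, this gives
\[
	\sum_{j=1}^\nu f(\Lambda_j)-f(Z)
	\geq(e-n)\left(\sum_{j=1}^\nu h_{m+a}(\Lambda_j\cap Z_i)-h_{m+a}(Z_i)\right)
	\geq\frac{(e-n)\,\nu'}{2\,n!}
	\geq n\,\nu'\geq\nu .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Consider the section $s_0:=\beta\cdot\pi^*F$ of $N$.
At every point of $P$, the map $\pi$ is \'etale and $\beta$ is nonzero, so the divisor of $s_0$ has a node there.
The sections
\[
	t\cdot\pi^*\!\left(\frac{\partial F}{\partial x_i}\right)\in H^0(X,N)
	\qquad\big(t\in H^0(X,A\otimes B),\ 0\leq i\leq n\big)
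\]
have common zero set exactly $P$, because $A\otimes B$ is globally generated and the partial derivatives of $F$ have common zero set $Z$.
Thus, $s_0$ and $P$ satisfy the assumptions of Proposition~\ref{proposition_Smoothing}.

Since $N$ is globally generated, every point of $P$ has rank $1$.
By Propositions~\ref{proposition_Symmetry} and~\ref{proposition_Flat}, there exist an independent flat $S\subseteq P$ and a partition $\Lambda_1,\ldots,\Lambda_\nu$ of $Z$ with $|S|=\sum_j(f(\Lambda_j)-1)$.
Lemmas~\ref{lemma_PartitionRank} and~\ref{lemma_TotalRank} yield
\[
	|S|\geq f(Z)-n\geq h^0(X,N)-\ell\,\kappa(n,a)-n ,
\]
and Proposition~\ref{proposition_Smoothing} gives the regular components.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThmIntro}]
Choose $b_0$ such that $M\otimes L^b$ is globally generated for all $b\geq b_0$.
Every large $d$ can be written as $d=k\,m+b$ with $m$ odd and $b_0\leq b<b_0+2k$.
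Then $M\otimes L^d=A^m\otimes B$, where $B=M\otimes L^b$ is one of $2k$ fixed line bundles.
Applying Theorem~\ref{MainThm} to each of them gives a constant $c$ that works for all large $d$.
We increase $c$ so that the range of $\delta$ is empty for the finitely many remaining $d$.
\end{proof}

On projective space, the automorphisms show that a positive constant is unavoidable.

\begin{corollary}\label{corollary_Pn}
For every $n\geq 3$, there is a constant $c_n$ such that, for all $d\geq n+2$,
\[
	\binom{d+n}{n}-c_n\ \leq\ \dreg(\OO_{\PP^n}(d))\ \leq\ \binom{d+n}{n}-(n+1)^2 .
\]
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{MainThmIntro}.
A nodal hypersurface of degree $d\geq n+2$ in $\PP^n$ has canonical singularities and an ample canonical class, and thus a finite automorphism group.
Its orbit under $\PGL_{n+1}(\C)$ has dimension $(n+1)^2-1$.
A regular component contains such an orbit and has dimension $\binom{d+n}{n}-1-\delta$.
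\end{proof}

The regular components need not be the only ones.
To see this, we compare them with the classical surfaces whose nodes form a complete intersection, as in \cite{Klo26}.

\begin{corollary}
Let $L$ be an ample line bundle on a smooth projective threefold $X$.
For all large $j$ and $\delta:=j^3\,c_1(L)^3$, the Severi variety $V_\delta(L^{2j})$ has a regular component and a component of strictly larger dimension.
\end{corollary}
\begin{proof}
We have $\dim|L^{2j}|=4\delta/3+O(j^2)$.
By Theorem~\ref{MainThmIntro}, there is a regular component, and its dimension is $\delta/3+O(j^2)$.

Three general sections of $L^j$ meet transversally in $\delta$ points.
A general quadratic form in them has nodes at these points and, by Bertini's theorem, no other singularities.
By the Koszul complex and Kodaira vanishing, the span of the three sections is the space of all sections of $L^j$ through the nodes.
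Hence, the surface determines this span.
The dimension of $V_\delta(L^{2j})$ is therefore at least that of the Grassmannian of $3$--dimensional subspaces of $H^0(X,L^j)$, which is $\delta/2+O(j^2)$.
\end{proof}

\section*{Conclusion and future work}

On a smooth projective variety of dimension at least three, the number of parameters is, up to a constant, the only restriction on the number of independent nodes in the powers of an ample line bundle.
This determines $\dreg$ up to a bounded error, and hence all nonconstant terms of its expansion in the degree.

The exact value of $\dreg$ remains open.
Our divisors are small deformations of a more singular one, so the method always produces families of positive dimension modulo automorphisms.
It would be interesting to know whether the upper bound in Corollary~\ref{corollary_Pn} is attained for all large $d$, and whether Theorem~\ref{MainThmIntro} extends from nodes to arbitrary simple singularities.

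\end{document}
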